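\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\newtheorem*{theorem*}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}
\newtheorem{de}[prop]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\SK}{SK}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SB}{SB}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\pr}{pr}
\newcommand{\Chb}{\overline{\Ch}{}}
\newcommand{\Fp}{\mathbb{F}_p}
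\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KK}{\mathcal{K}}

\begin{document}

\title[Operations on norm one groups]{Operations on norm one groups and Suslin's conjecture on $\SK_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove, for all primes and in all characteristics, Suslin's conjecture that the reduced Whitehead group of a central simple algebra $A$ is generically non-trivial unless the index of $A$ is squarefree. Equivalently, the variety $\SL_1(A)$ is retract rational if and only if the index is squarefree. The proof treats Chow classes on $\SL_1(A)$ as operations and studies how they change under multiplication by a commutator. For division algebras of degree $p^2$ we find a non-constant operation which does not change at all.
\end{abstract}
\maketitle

{ \hypersetup{hidelinks} \tableofcontents }

\section{Introduction}
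Whether a group of matrices is generated by its most obvious elements is one of the oldest questions of algebraic K-theory. For a central simple algebra $A$ over an infinite field $F$, Tannaka and Artin asked whether every element of reduced norm $1$ is a product of commutators, that is, whether the reduced Whitehead group
$$\SK_1(A) = \lbrace a \in A^\times \mid \Nrd(a) = 1 \rbrace / [A^\times,A^\times]$$
is trivial. This is also the basic case of the Kneser-Tits problem, for which we refer to \cite{Gille} and to the recent work \cite{Ces}. Wang \cite{Wang} gave a positive answer when the index $\ind(A)$ is squarefree, and Platonov \cite{Platonov} found counterexamples of index $p^2$ over certain valued fields. By a theorem of Voskresenski\u{\i} \cite{Vos}, the norm one groups $\SL_1(A)$ of these counterexamples are not rational varieties.

Over many fields, for instance over number fields, the group $\SK_1(A)$ vanishes for all $A$. In 1991 Suslin \cite{SuslinSK} conjectured that Wang's theorem is nevertheless sharp for each individual algebra: if $\ind(A)$ is not squarefree, then $\SK_1(A \otimes_F K) \neq 0$ for some field extension $F \subset K$. Merkurjev proved this when $\ind(A)$ is divisible by $4$, first using Rost's description of $\SK_1$ of biquaternion algebras \cite{Mer93} and later using the K-cohomology of $\SL_1(A)$ \cite{Mer06}. Cohomological invariants aimed at the odd primes were studied by Suslin \cite{SuslinSK}, Kahn \cite{Kahn} and Wouters \cite{Wouters}. A proof for all primes, which as far as we remember also goes through Chow groups of $\SL_1(A)$, was announced in the preprint \cite{MerPre} of Merkurjev. We know of no published version of it and have not been able to compare it with our argument, while later accounts such as \cite{Bhaskhar} record the conjecture as settled for indices divisible by $4$. Nothing below depends on that preprint. Our aim is to prove the conjecture without any restriction on the prime or on the field.
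\begin{theorem*}[see Theorem \ref{Main theorem} and Corollary \ref{Retract rationality}]
Let $A$ be a central simple algebra over a field $F$ and let $K$ be the function field of $\SL_1(A)$. If $\ind(A)$ is divisible by the square of a prime $p$, then $\SK_1(A \otimes_F K)$ contains an element of order $p$. In particular, $\SL_1(A)$ is retract rational if and only if $\ind(A)$ is squarefree.
\end{theorem*}

We borrow our strategy from Wittich's computation \cite{Wittich} of the operations on Milnor-Witt K-theory, which builds on work of Garrel \cite{Garrel} and Vial \cite{Vial}. (The conjecture of Suslin mentioned at the end of \cite{Wittich} is a different one.) That computation has three steps. One first lists the operations on the generators of the theory. This makes it possible to define the shifts of an arbitrary operation, which record the effect of adding one generator to the argument. Finally, an operation whose shifts vanish is constant, because the generators generate. We use this last step in the opposite direction: a non-constant operation with vanishing shifts shows that a proposed set of generators does not generate.

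Let $D$ be a division algebra of degree a power of $p$. Our operations are defined on $\SL_1(D)$ and the proposed generators are the commutators. The operations take values in mod $p$ Chow groups, from which we discard all cycles that lower the index of $D$. This is a variant of Vishik's isotropic Chow groups \cite{Vishik}. Its advantage is that it does not distinguish $\PGL_1(D)$ from a projective space, so that commutators are parametrized by a variety which behaves as if it were complete. In prime degree the commutators do generate, and as in \cite{Wittich} the shifts lead to divided powers. This gives a new proof of a theorem of Karpenko and Merkurjev \cite{KM}.
\begin{theorem*}[see Theorem \ref{Prime degree}]
If $D$ has degree $p$, then the operations on $\SL_1(D)$ have a basis consisting of the divided powers $\lambda_0,\dotsc,\lambda_{p-1}$ of one operation $\lambda$ of degree $p+1$.
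\end{theorem*}
The operation $\lambda$ is the value of a differential in the Brown-Gersten spectral sequence, and therefore has a counterpart $\sigma$ for algebras of arbitrary degree. We show that $\sigma$ is non-zero if $D$ has degree $p^2$. On the other hand, an operation of positive degree less than $\deg(D)$ vanishes on commutators. The inequality $p+1 < p^2$ then gives the result from which the conjecture follows.
\begin{theorem*}[see Theorem \ref{Vanishing shifts}]
If $D$ has degree $p^2$, then there is a non-constant operation on $\SL_1(D)$ all of whose shifts vanish.
\end{theorem*}
As a further consequence, for algebras of index $p^k$ with $k \geq 2$, the stable birational class of $\SL_1(A)$ determines the subgroup of the Brauer group generated by $A$, see Corollary \ref{Amitsur}.

After fixing notation in Section \ref{Section 2}, we collect the known results that we need about $\SK_1(A)$ and $\SL_1(A)$ in Section \ref{Section 3}. Section \ref{Section 4} introduces the target of our operations. Section \ref{Section 5} deals with operations on generators, and Section \ref{Section 6} with the shifts and their kernel. The case of prime degree is worked out in Section \ref{Section 7}, and the operation $\sigma$ is constructed in Section \ref{Section 8}. Section \ref{Section 9} contains the proof of the conjecture and its consequences.

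\section{Conventions and Notations}\label{Section 2}
We fix a field $F$ and a prime $p$, which is allowed to be the characteristic of $F$. Algebras are central simple and finite-dimensional. A variety is a separated scheme of finite type over a field, and subvarieties are closed and integral. The following notations are used throughout:
\begin{center}
\begin{tabular}{ l l }
$A_K$, $X_K$ & Base change to a field extension $F \subset K$\\
$\overline{F}$ & An algebraic closure of $F$\\
$G_A$ & The algebraic group $\SL_1(A)$\\
$\PP(A)$ & The projective space of lines in the vector space $A$\\
$P_A$ & The algebraic group $\PGL_1(A) = \lbrace \Nrd \neq 0 \rbrace \subset \PP(A)$\\
$\SB_r(A)$ & The variety of right ideals of reduced dimension $r$ in $A$\\
$\CH$, $\Ch$ & Chow groups, and Chow groups modulo $p$\\
$\Chb$ & The quotient of $\Ch$ from Definition \ref{Definition of Chb}\\
$\KK_j$ & The Zariski sheaf associated with Quillen's $K_j$
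\end{tabular}
\end{center}
The commutator $[u,v] = uvu^{-1}v^{-1}$ of two units does not change if they are multiplied by scalars. It thus defines a morphism $P_A \times P_A \rightarrow G_A$, which we denote in the same way.

\section{Recollection of Reduced Whitehead Groups}\label{Section 3}
General references for the first half of this section are \cite[\S 23]{Draxl} and \cite[Chapter 2]{GSz}.
\begin{de}
The reduced Whitehead group $\SK_1(A)$ of an $F$-algebra $A$ is the kernel of $\Nrd \colon K_1(A) \rightarrow F^\times$. For infinite $F$ it equals $G_A(F)/[A^\times,A^\times]$. The generic element $g_A \in \SK_1(A_{F(G_A)})$ is the class of the generic point of $G_A$.
\end{de}
\begin{lem}\label{Standard facts}
Let $A$ be an $F$-algebra.
\begin{enumerate}
\item[(i)] The groups $\SK_1(A)$ and $\Nrd(A^\times)$ only depend on the Brauer class of $A$.
\item[(ii)] The group $\SK_1(A)$ is killed by $\ind(A)$, and its $p$-primary part is trivial unless $p^2$ divides $\ind(A)$.
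\item[(iii)] If $F$ is infinite, then $\SK_1(A)$ is the group of $R$-equivalence classes of $G_A(F)$.
\item[(iv)] If $p^j$ divides $\ind(A)$, then $\ind(A_K) = p^j$ for some finite extension $F \subset K$.
\end{enumerate}
\end{lem}
\begin{proof}
For (i) and (ii), of which the latter contains Wang's theorem, see the references above. Part (iii) is in \cite[\S 18.2]{Vos}. For (iv), let $E$ be a finite Galois splitting field of $A$ and let $E_0$ be the fixed field of a Sylow $p$-subgroup. Then $\ind(A_{E_0})$ is the $p$-part of $\ind(A)$. The extension $E_0 \subset E$ is a tower of extensions of degree $p$, each of which divides the index by $1$ or by $p$. One of the fields in this tower does the job.
\end{proof}
If $K$ is an infinite extension of $F$, then $G_A(K)$ is Zariski dense, as reductive groups are unirational. For every non-empty open $U \subset G_A$ we therefore have
\begin{equation}\label{Density}
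G_A(K) = U(K) \cdot U(K)^{-1}.
\end{equation}
\begin{lem}\label{Generic order}
The order of $g_A$ kills $\SK_1(A_K)$ for every field extension $F \subset K$.
\end{lem}
\begin{proof}
Algebras over finite fields are split, so let $K$ be infinite. If $m$ is the order of $g_A$, then the $m$-th power of the generic point is a product of commutators. This identity spreads out to a non-empty open $U \subset G_A$. Hence $m$ kills the classes of all elements of $U(K)$, and these generate the abelian group $\SK_1(A_K)$ by \eqref{Density}.
\end{proof}
We next state what we need about the variety $G_A$.
\begin{thm}\label{Group varieties}
Let $A$ be an $F$-algebra of degree $n \geq 2$.
\begin{enumerate}
\item[(i)] If $A$ is split, then $\CH^i(G_A) = 0$ for all $i > 0$.
\item[(ii)] The group $H^1(G_A,\KK_2)$ is infinite cyclic. Field extensions and the block embeddings $G_{M_{m}(A)} \rightarrow G_{M_{m+1}(A)}$ induce isomorphisms on $H^1(-,\KK_2)$. The pullback of $\xi \in H^1(G_A,\KK_2)$ along the multiplication of $G_A$ is $\pr_1^*\xi + \pr_2^*\xi$.
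\item[(iii)] There is an isomorphism
$$K_1(G_A) \cong K_1(F) \oplus \bigoplus_{i=1}^{n-1} K_0(A^{\otimes i}),$$
which is compatible with field extensions and in which the first summand consists of the constant classes.
\end{enumerate}
\end{thm}
Parts (i) and (iii) are contained in Suslin's paper \cite{SuslinK}, see also \cite{Levine}. Part (ii) is a special case of the following result from \cite[\S 4]{BD}, see also \cite[Part 2, \S 6]{GMS}: for a simply connected semisimple group over any field, $H^1(-,\KK_2)$ is functorially isomorphic to the group of Weyl and Galois invariant integral quadratic forms on the cocharacter lattice. Applied to $G_A \times G_A$, this shows that a class on the product is determined by its restrictions to the two factors, which gives the last assertion of (ii).

Finally, a smooth variety $X$ over a field has a Brown-Gersten spectral sequence \cite{BG}, which we index as
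$$E_2^{i,j} = H^i(X,\KK_j) \Longrightarrow K_{j-i}(X), \qquad d_r \colon E_r^{i,j} \rightarrow E_r^{i+r,j+r-1}.$$
It is contravariant for arbitrary morphisms, including extensions of the base field, and it agrees with the coniveau spectral sequence \cite{GilletSoule}. We have $E_2^{i,j} = 0$ for $i > j$, and $E_2^{i,i} = \CH^i(X)$ compatibly with pullbacks \cite{Gillet}. We will use two of its properties.
\begin{enumerate}
\item[(BG1)] Each $E_r^{i,i}$ is a quotient of $\CH^i(X)$. For $i \geq 1$ the kernel of $\CH^i(X) \rightarrow E_\infty^{i,i}$ is killed by $(i-1)!$, see \cite[Example 15.3.6]{Fulton}.
\item[(BG2)] Each $E_r^{1,2}$ is a subgroup of $H^1(X,\KK_2)$, and $E_\infty^{1,2}$ is naturally a quotient of the kernel of $K_1(X) \rightarrow H^0(X,\KK_1)$.
\end{enumerate}

\section{Chow Groups modulo Index Reduction}\label{Section 4}
We begin with a well-known way of finding generators for the Chow ring of a fibration.
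\begin{lem}\label{Fibration}
Let $f \colon X \rightarrow Y$ be a smooth morphism of smooth varieties. Let $R \subset \Ch(X)$ be a subring which maps onto $\Ch(X_y)$ for every point $y \in Y$, closed or not. Then $\Ch(X)$ is spanned by the classes $r \cdot f^*b$ with $r \in R$ and $b \in \Ch(Y)$.
\end{lem}
\begin{proof}
For a reduced closed subscheme $Z \subset Y$ put $X_Z = f^{-1}(Z)$. The group $\Ch(X_Z)$ is a module over $\Ch(X)$ by \cite[\S 8.1]{Fulton}. We show by noetherian induction that it is spanned by the $r \cdot f^*b$ with $b \in \Ch(Z)$. We may assume that $Z$ is integral with generic point $y$. Then $\Ch(X_y)$ is the quotient of $\Ch(X_Z)$ by the images of the groups $\Ch(X_{Z'})$ with $Z' \subsetneq Z$, and the class $r \cdot f^*[Z]$ maps to the restriction of $r$ to $X_y$. The assumption on $R$ and the induction hypothesis give the claim.
\end{proof}
From here until the end of Section \ref{Section 7}, we fix a division algebra $D$ over $F$ of degree $n = p^k$ with $k \geq 1$, and we write $G = G_D$ and $P = P_D$. We call a field extension $F \subset K$ \emph{reducing} if $D_K$ is not a division algebra. This happens if and only if the smooth projective variety $S = \SB_{n/p}(D)$ has a $K$-point \cite[Proposition 1.17]{KMRT}. If a finite extension of $K$ of degree prime to $p$ is reducing, then so is $K$. In particular, all closed points of $S$ have degree divisible by $p$.
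\begin{de}\label{Definition of Chb}
For an $F$-variety $X$, we let $\Chb(X)$ be the quotient of $\Ch(X)$ by the classes of all subvarieties $Z \subset X$ whose function field $F(Z)$ is reducing.
\end{de}
For example, we have $\Chb(\Spec F) = \Fp$.
\begin{lem}\label{Properties of Chb}
Let $X$ be a smooth $F$-variety.
\begin{enumerate}
\item[(i)] The group $\Chb(X)$ is the cokernel of the pushforward $\Ch(X \times S) \rightarrow \Ch(X)$.
\item[(ii)] Products, pullbacks and proper pushforwards for smooth varieties descend to $\Chb$, and $\Chb(X \times \PP^{N-1}) = \Chb(X)[h]/(h^N)$, where $h$ is the hyperplane class.
\item[(iii)] If $U \subset X$ is open and the residue fields of all points of $X \setminus U$ are reducing, then $\Chb(X) \rightarrow \Chb(U)$ is an isomorphism.
\end{enumerate}
\end{lem}
\begin{proof}
If $F(Z)$ is reducing, then $[Z]$ is the pushforward of the closure of the graph of a rational map $Z \dashrightarrow S$. Conversely, let $T \subset X \times S$ be a subvariety with image $Z \subset X$. Its pushforward vanishes modulo $p$ unless $F(Z) \subset F(T)$ is finite of degree prime to $p$, and in this case $F(Z)$ is reducing because $F(T)$ is. This shows (i). Part (ii) follows from (i) by the projection formula, base change and the projective bundle theorem for $X$ and $X \times S$. Part (iii) follows from the localization sequence, since a subvariety of $U$ and its closure in $X$ have the same function field.
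\end{proof}
The next lemma will be our way of showing that classes survive in $\Chb$.
\begin{lem}\label{Nothing is lost}
Let $X$ be a smooth $F$-variety such that $\Ch(X) \rightarrow \Ch(X_K)$ is surjective for every reducing extension $F \subset K$. Then $\Chb(X) = \Ch(X)$.
\end{lem}
\begin{proof}
All residue fields of $S$ are reducing. Lemma \ref{Fibration} therefore applies to $X \times S \rightarrow S$ and shows that $\Ch(X \times S)$ is spanned by external products $a \times b$ of homogeneous classes. The pushforward of $a \times b$ to $X$ is zero if $b$ has positive dimension. If $b$ is a zero-cycle, it is $\deg(b)a$, which is zero as well because $p$ divides $\deg(b)$. Now apply Lemma \ref{Properties of Chb} (i).
\end{proof}

\section{Warmup: Operations on the Generators}\label{Section 5}
By an \emph{operation} of degree $d$ on a smooth $F$-variety $V$ we mean a family of maps of sets $\varphi \colon V(X) \rightarrow \Chb^d(X)$ which is natural in the smooth $F$-variety $X$. By the Yoneda lemma this is just a class $\varphi \in \Chb^d(V)$, with $\varphi(x) = x^*\varphi$. The operations of degree $0$ on $G$ are the constants $\Fp$, and an operation $\varphi$ of positive degree on $G$ satisfies $\varphi(1) = 0$.

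Commutators are parametrized by $P \times P$, so we start with operations on powers of $P$. The hyperplane class of $\PP(D)$ restricts to an operation $h$ of degree $1$ on $P$. We write $h_i$ for its pullback along the $i$-th projection of $P^r$.
\begin{prop}\label{Operations on generators}
For every smooth $F$-variety $X$ and every $r \geq 1$ we have
$$\Chb(X \times P^r) = \Chb(X)[h_1,\dotsc,h_r]/(h_1^{n^2},\dotsc,h_r^{n^2}).$$
Moreover, $h(uv) = h(u) + h(v)$ for all $u,v \in P(X)$. In particular $h(uvu^{-1}) = h(v)$.
\end{prop}
\begin{proof}
A point of $\PP(D) \setminus P$ with residue field $K$ yields a non-zero element of $D_K$ which is not invertible, so that $K$ is reducing. The first claim thus follows from parts (ii) and (iii) of Lemma \ref{Properties of Chb}. Since the multiplication of $D$ is bilinear, the pullback of $\mathcal{O}(1)$ along the multiplication of $P$ is $\mathcal{O}(1,1)$, which gives the second claim.
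\end{proof}
We compare this with the classical computation in the split case.
\begin{lem}\label{Split case}
For every smooth $\overline{F}$-variety $X$ we have $\Ch(X \times \PGL_n) = \Ch(X)[h]/(h^n)$.
\end{lem}
\begin{proof}
Let $\Delta \subset \PP(M_n)$ be the complement of $\PGL_n$ and let $\tilde{\Delta} \subset \PP(M_n) \times \PP^{n-1}$ be the variety of pairs consisting of a matrix and a line in its kernel. The projection $\tilde{\Delta} \rightarrow \Delta$ is proper and surjective on points with values in any field, so $\Ch(X \times \tilde{\Delta}) \rightarrow \Ch(X \times \Delta)$ is surjective. Since $\tilde{\Delta}$ is a projective subbundle of the trivial bundle over $\PP^{n-1}$, every class on $X \times \tilde{\Delta}$ is the restriction of a class on $X \times \PP(M_n) \times \PP^{n-1}$. Furthermore, $\tilde{\Delta}$ has codimension $n$ and is the zero scheme of a section of $\mathcal{O}(1,1)^{\oplus n}$. If $t$ is the hyperplane class of $\PP^{n-1}$, its class modulo $p$ is therefore
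$$(h+t)^n = h^n + t^n = h^n,$$
where we use that $n$ is a power of $p$. Hence the image of $\Ch(X \times \Delta)$ in $\Ch(X \times \PP(M_n))$ is the ideal generated by $h^n$, and we conclude by the localization sequence.
\end{proof}
\begin{cor}\label{Low degree}
If $\varphi$ is an operation of degree $d$ on $G$ with $0 < d < n$, then $\varphi([u,v]) = 0$ for all smooth $F$-varieties $X$ and all $u,v \in P(X)$.
\end{cor}
\begin{proof}
Lift $\varphi$ to $\Ch^d(G)$. As $P \times P$ is open in $\PP(D) \times \PP(D)$, the pullback of this lift along the commutator map is given by a homogeneous polynomial $f(h_1,h_2)$ of degree $d$ with coefficients in $\Fp$. By Theorem \ref{Group varieties} (i), it vanishes over $\overline{F}$. By Lemma \ref{Split case} the polynomial $f$ thus lies in the ideal $(h_1^n,h_2^n)$, and $d < n$ forces $f = 0$.
\end{proof}

\section{Shifts for Operations on \texorpdfstring{$\SL_1(D)$}{SL1(D)}}\label{Section 6}
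The two results of this section are our analogues of \cite[Propositions 7.5 and 7.8]{Wittich}.
\begin{prop}\label{Shifts}
There are unique linear maps $\partial_{i,j} \colon \Chb^d(G) \rightarrow \Chb^{d-i-j}(G)$ for $1 \leq i,j < n^2$ such that
$$\varphi(x[u,v]) = \varphi(x) + \sum_{i,j} h(u)^i h(v)^j \, \partial_{i,j}(\varphi)(x)$$
for all $\varphi \in \Chb^d(G)$, all smooth $F$-varieties $X$, all $x \in G(X)$ and all $u,v \in P(X)$.
\end{prop}
\begin{proof}
It is enough to consider $X = G \times P \times P$ with its three projections $x$, $u$ and $v$. By Proposition \ref{Operations on generators} there are unique $\varphi_{i,j} \in \Chb^{d-i-j}(G)$ for $0 \leq i,j < n^2$ with
$$\varphi(x[u,v]) = \sum_{i,j} h(u)^i h(v)^j \varphi_{i,j}(x).$$
Restricting to $u = 1$ and to $v = 1$ shows that $\varphi_{0,0} = \varphi$ and that all other $\varphi_{i,j}$ with $ij = 0$ vanish. We set $\partial_{i,j}(\varphi) = \varphi_{i,j}$.
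\end{proof}
We call the operations $\partial_{i,j}(\varphi)$ the \emph{shifts} of $\varphi$. A \emph{product of commutators} is an element $[u_1,v_1] \cdots [u_m,v_m] \in G(X)$ with $u_i,v_i \in P(X)$. If $g_D$ is trivial, the identity of $G$ is a product of commutators only on some open subset, which a priori says nothing about classes of positive codimension. Here the passage from $\Ch$ to $\Chb$ pays off.
\begin{prop}\label{Kernel of shifts}
Suppose that the generic element $g_D$ is trivial. Then an operation on $G$ which vanishes on all products of commutators is zero. In particular, an operation all of whose shifts vanish is constant.
\end{prop}
\begin{proof}
Write the generic point of $G$ as a product of $m$ commutators. Let $W = P^{2m}$, let $\overline{W} = \PP(D)^{2m}$ and let
$$w \colon W \rightarrow G, \quad (u_1,v_1,\dotsc,u_m,v_m) \mapsto [u_1,v_1] \cdots [u_m,v_m].$$
Then $w$ has a rational section. Let $\Gamma \subset G \times \overline{W}$ be the closure of its graph and let $\pi \colon G \times \overline{W} \rightarrow G$ be the projection. As $\pi$ is proper and maps $\Gamma$ birationally onto $G$, every $\varphi \in \Chb(G)$ satisfies
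\begin{equation}\label{Correspondence}
\varphi = \pi_*(\pi^*\varphi \cdot [\Gamma]).
\end{equation}
The graph of the section lies in the image of the closed embedding $\iota = (w,\id) \colon W \rightarrow G \times W$. Hence $\Gamma \cap (G \times W) = \iota(Z)$ for a subvariety $Z \subset W$. By the projection formula, the restriction of $\pi^*\varphi \cdot [\Gamma]$ to $G \times W$ is $\iota_*(w^*\varphi \cdot [Z])$.

Now assume that $\varphi$ vanishes on all products of commutators. Then $w^*\varphi = 0$, so this restriction is zero. But $\Chb(G \times \overline{W}) \rightarrow \Chb(G \times W)$ is an isomorphism by Lemma \ref{Properties of Chb} (iii). Therefore $\pi^*\varphi \cdot [\Gamma] = 0$, and \eqref{Correspondence} gives $\varphi = 0$.

If all shifts of $\varphi$ vanish, then $\varphi - \varphi(1)$ vanishes on products of commutators by induction on the number of factors. This gives the second claim.
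\end{proof}

\section{Computing the Operations in Prime Degree}\label{Section 7}
In this section $D$ has degree $n = p$, so that $G$ has dimension $p^2-1 = (p-1)(p+1)$. By Wang's theorem $g_D$ is trivial, and Proposition \ref{Kernel of shifts} is available. The possible shifts are restricted by the commutator identities
\begin{equation}\label{Commutator identities}
[uu',v] = [uu'u^{-1},uvu^{-1}][u,v], \qquad [u,v][v,u] = 1, \qquad [u,u] = 1.
\end{equation}
They will single out the polynomial
$$\omega(h_1,h_2) = h_1h_2^p - h_1^ph_2.$$
\begin{lem}\label{Biadditive}
Let $f \in \Chb(P^2)$ be homogeneous of degree at most $p^2-1$. Suppose that the identities
$$f(h_1+h_2,h_3) = f(h_1,h_3) + f(h_2,h_3), \quad f(h_1,h_2) + f(h_2,h_1) = 0, \quad f(h_1,h_1) = 0$$
hold in $\Chb(P^3)$. Then $f$ is a scalar multiple of $\omega$.
\end{lem}
\begin{proof}
Represent $f$ by a polynomial of degree less than $p^2$ in each variable. The first two identities then only involve exponents less than $p^2$, so they are identities of polynomials by Proposition \ref{Operations on generators}. Thus $f$ is additive in both variables and antisymmetric. Being homogeneous, it is a multiple of $h_1h_2$, of $\omega$ or of $h_1^ph_2^p$. The third identity rules out $h_1h_2$. The monomial $h_1^ph_2^p$ is ruled out by antisymmetry if $p$ is odd and by the bound on the degree if $p = 2$.
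\end{proof}
The description of the ring $\Ch(G)$ contained in the next theorem is due to Karpenko and Merkurjev \cite{KM}, who obtain it from a motivic decomposition of a compactification of $G$.
\begin{thm}\label{Prime degree}
Let $D$ be a division algebra of degree $p$. Then $\Chb(G) = \Ch(G)$, and there is an operation $\lambda$ of degree $p+1$ with
$$\lambda(x[u,v]) = \lambda(x) + \omega(h(u),h(v)).$$
The divided powers $\lambda_l = \lambda^l/l!$ with $0 \leq l \leq p-1$ form a basis of $\Ch(G)$, and they satisfy $\lambda_l(x^m) = m^l\lambda_l(x)$ for all positive integers $m$.
\end{thm}
\begin{proof}
Every reducing field splits $D$. Hence $\Chb(G) = \Ch(G)$ by Theorem \ref{Group varieties} (i) and Lemma \ref{Nothing is lost}.

\medskip

Step 1: There is a non-zero operation of positive degree.

The variety $G$ is the open subset $t \neq 0$ of the hypersurface $\Nrd(a) = t^p$ in $\PP(D \oplus F)$. The closed points of the complement have reducing residue fields, so their degrees are divisible by $p$. By the localization sequence, the degree modulo $p$ is well-defined on the Chow group of zero-cycles on $G$. It follows that the class of the point $1$ is non-zero in $\Ch^{p^2-1}(G)$.

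\medskip

Step 2: Construction of $\lambda$.

Let $\lambda$ be a non-zero operation of least positive degree. Its shifts have smaller degree and are thus constant. This means that
$$\lambda(x[u,v]) = \lambda(x) + f(h(u),h(v))$$
for some $f \in \Chb(P^2)$ of the same degree as $\lambda$, and $f \neq 0$ by Proposition \ref{Kernel of shifts}. We apply $\lambda$ to the identities \eqref{Commutator identities}. As $h$ is additive and invariant under conjugation, we obtain the three identities of Lemma \ref{Biadditive}. So $\lambda$ has degree $p+1$, and after rescaling we have $f = \omega$.

For $l \leq p-1$ the class $\omega^l$ is non-zero in $\Chb(P^2)$, since it contains the monomial $h_1^lh_2^{pl}$. Therefore $\lambda_0,\dotsc,\lambda_{p-1}$ are non-zero, and they are linearly independent because their degrees are distinct. They satisfy
\begin{equation}\label{Shift of divided powers}
\lambda_l(x[u,v]) = \sum_{j=0}^l \lambda_j(x) \frac{\omega(h(u),h(v))^{l-j}}{(l-j)!}.
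\end{equation}
The operation $x \mapsto \lambda(x^m) - m\lambda(x)$ vanishes on products of commutators, so it is zero by Proposition \ref{Kernel of shifts}. This gives the formula for $\lambda_l(x^m)$.

\medskip

Step 3: The operations $\lambda_l$ span $\Ch(G)$.

Let $\varphi$ be a non-zero operation of degree $e$ with $0 < e \leq p^2-1$. By induction on $e$, its shifts lie in the span of the $\lambda_l$, and by Proposition \ref{Kernel of shifts} they are not all zero. We can hence write
$$\varphi(x[u,v]) = \varphi(x) + \sum_{l=0}^s \lambda_l(x) f_l(h(u),h(v)),$$
where $f_l \in \Chb(P^2)$ has degree $e - l(p+1) > 0$ and $f_s \neq 0$. In particular $s \leq p-2$. Using this formula twice together with \eqref{Shift of divided powers}, we get
$$\varphi(x[u',v'][u,v]) - \varphi(x) = \lambda_s(x) \bigl( f_s(h(u'),h(v')) + f_s(h(u),h(v)) \bigr) + \dotsb,$$
where the omitted terms are products of some $\lambda_l(x)$ with $l < s$ and a polynomial in $h(u')$, $h(v')$, $h(u)$ and $h(v)$. Now multiply the identities \eqref{Commutator identities} by $x$ from the left and apply $\varphi$. By Proposition \ref{Operations on generators} we may compare the coefficients of $\lambda_s(x)$ in $\Chb(G \times P^3)$, and we find that $f_s$ satisfies the assumptions of Lemma \ref{Biadditive}. Thus $f_s = c\omega$ with $c \in \Fp$, and $e = (s+1)(p+1)$.

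By \eqref{Shift of divided powers}, the shifts of $\varphi - c\lambda_{s+1}$ only involve the $\lambda_l$ with $l < s$. If this operation were non-zero, the same argument would give $e = (s'+1)(p+1)$ for some $s' < s$, which is absurd. Therefore $\varphi = c\lambda_{s+1}$.
\end{proof}

\section{The Operation \texorpdfstring{$\sigma$}{sigma}}\label{Section 8}
The construction of $\lambda$ relies on Wang's theorem and is therefore confined to prime degree. We now give a second construction which works for every algebra $A$ of degree at least $2$. In this section the Brown-Gersten spectral sequence is localized at $p$.

Let $\xi$ be a generator of the infinite cyclic group $H^1(G_A,\KK_2)$. For $2 \leq r < p$, the image of $d_r \colon E_r^{1,2} \rightarrow E_r^{r+1,r+1}$ is killed by $r!$ according to (BG1), so it is zero. Hence $\xi$ lies in $E_p^{1,2}$, and $d_p(\xi)$ is an element of the quotient $E_p^{p+1,p+1}$ of $\CH^{p+1}(G_A) \otimes \Z_{(p)}$.
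\begin{de}
A class $\sigma \in \Ch^{p+1}(G_A)$ is \emph{distinguished} if it is the reduction modulo $p$ of a preimage of $d_p(\xi)$ in $\CH^{p+1}(G_A) \otimes \Z_{(p)}$, for one of the two generators $\xi$.
\end{de}
Distinguished classes always exist. By the naturality of the spectral sequence, they are preserved by pullback along any morphism between norm one groups which induces an isomorphism on $H^1(-,\KK_2)$. This applies to field extensions and block embeddings by Theorem \ref{Group varieties} (ii). It also applies to translations by rational points, since these are automorphisms of the underlying variety.

That the spectral sequences of these varieties have non-trivial differentials is not new. This goes back to Suslin, and we refer to \cite{Mer06} and \cite{Yagunov} for closely related statements. We prove the version that we need.
\begin{prop}\label{Differential}
If $B$ is a division algebra of degree $p$, then every distinguished class on $G_B$ is a non-zero multiple of $\lambda$.
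\end{prop}
\begin{proof}
As $B$ has a splitting field of degree $p$, Theorem \ref{Group varieties} (i) and a transfer argument show that $\CH^i(G_B)$ is killed by $p$ for $i > 0$. These groups are thus described by Theorem \ref{Prime degree}, and it suffices to prove that $d_p(\xi) \neq 0$. Assume that $d_p(\xi) = 0$.

We claim that $\xi$ is then a permanent cycle. Suppose that it survives to the page $E_r$ with $r > p$. The group $E_r^{r+1,r+1}$ is zero unless $r+1 = l(p+1)$ with $2 \leq l \leq p-1$, and in this case it is generated by the image of $\lambda_l$. Choose a positive integer $m$ which is a primitive root modulo $p$. The morphism $G_B \rightarrow G_B$, $x \mapsto x^m$ multiplies $\xi$ by $m$ according to Theorem \ref{Group varieties} (ii), and it multiplies $\lambda_l$ by $m^l$. By naturality we get $(m^l - m)d_r(\xi) = 0$. Since $m^l - m$ is prime to $p$, this gives $d_r(\xi) = 0$ and proves the claim.

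By (BG2) there are now an integer $c$ prime to $p$ and an element $y$ in the kernel of $K_1(G_B) \rightarrow H^0(G_B,\KK_1)$ which maps to $c\xi$. Over $\overline{F}$ the group $G_B$ becomes $\SL_p$, on which all units are constant. Hence $K_1(\SL_p) = K_1(\overline{F}) \oplus N$, where $N$ is the kernel of $K_1(\SL_p) \rightarrow H^0(\SL_p,\KK_1)$. For $1 \leq i \leq p-1$ the algebra $B^{\otimes i}$ has index $p$, so the image of $K_0(B^{\otimes i})$ in $K_0(B_{\overline{F}}^{\otimes i}) = \Z$ is $p\Z$. Theorem \ref{Group varieties} (iii) shows that
$$y_{\overline{F}} \in N \cap \bigl( K_1(\overline{F}) + pK_1(\SL_p) \bigr) = pN.$$
Therefore $c\xi_{\overline{F}}$ is divisible by $p$ in $H^1(\SL_p,\KK_2)$. This is a contradiction, because $\xi_{\overline{F}}$ generates this infinite cyclic group.
\end{proof}
\begin{prop}\label{Matrix algebras}
Let $B$ be an algebra of degree $p$ over any field, let $m \geq 1$ and let $\sigma$ be a distinguished class on $G_{M_m(B)}$. Then $\sigma$ generates the ring $\Ch(G_{M_m(B)})$. If $B$ is a division algebra, then $\sigma \neq 0$.
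\end{prop}
\begin{proof}
The second claim follows from Proposition \ref{Differential} by restricting to $G_B$. We prove the first one by induction on $m$, for all base fields at once. For $m = 1$ it follows from Theorem \ref{Group varieties} (i) if $B$ is split, and from Theorem \ref{Prime degree} and Proposition \ref{Differential} otherwise.

Let $m \geq 2$, and let $U$ be the open subset of the affine space $B^m$ given by the columns which generate a free right submodule of rank one. Taking the first column defines a morphism $f \colon G_{M_m(B)} \rightarrow U$. It is smooth, since over a splitting field it is the projection from $\SL_{mp}$ to the variety of $mp \times p$ matrices of rank $p$.

Let $y \in U$ be a point with residue field $K$. The submodule of $B_K^m$ generated by the corresponding column has a complement, which is free of rank $m-1$ for dimension reasons. So this column is the first column of some $M \in \GL_m(B_K)$. By Lemma \ref{Standard facts} (i) we can multiply the last column by a unit of $B_K$ to achieve $\Nrd(M) = 1$. The fiber of $f$ over $y$ then consists of the matrices
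$$M \cdot \begin{pmatrix} 1 & * \\ 0 & M' \end{pmatrix} \quad \text{with } \Nrd(M') = 1,$$
so it is the product of $G_{M_{m-1}(B_K)}$ and an affine space. By homotopy invariance, its Chow ring is that of $G_{M_{m-1}(B_K)}$. Under this identification, the restriction of $\sigma$ is its pullback along $M' \mapsto M \cdot \diag(1,M')$. This morphism is composed of a block embedding, a translation and a field extension. The restriction of $\sigma$ is thus distinguished, and it generates the mod $p$ Chow ring of the fiber by the induction hypothesis. Since $\Ch(U) = \Fp$, Lemma \ref{Fibration} finishes the proof.
\end{proof}
\begin{cor}\label{Sigma survives}
Let $D$ be a division algebra of degree $p^2$, and form $\Chb$ with respect to $D$. Then $\Chb(G_D) = \Ch(G_D)$, and every distinguished class $\sigma$ is a non-zero operation of degree $p+1$ on $G_D$.
\end{cor}
\begin{proof}
If $F \subset K$ is reducing, then $D_K \cong M_p(B)$ for a $K$-algebra $B$ of degree $p$. The class $\sigma_K$ is distinguished, so it generates the ring $\Ch((G_D)_K)$ by Proposition \ref{Matrix algebras}. In particular, $\Ch(G_D) \rightarrow \Ch((G_D)_K)$ is surjective, and Lemma \ref{Nothing is lost} gives the first claim. By Lemma \ref{Standard facts} (iv) we can choose $K$ such that $B$ is a division algebra. Then $\sigma_K \neq 0$ and hence $\sigma \neq 0$.
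\end{proof}

\section{Proving Suslin's Conjecture}\label{Section 9}
It remains to compare the degree of $\sigma$ with the bound from Corollary \ref{Low degree}.
\begin{thm}\label{Vanishing shifts}
Let $D$ be a division algebra of degree $p^2$. Then there is a non-constant operation on $G_D$ all of whose shifts vanish. Consequently, the generic element $g_D$ is non-trivial.
\end{thm}
\begin{proof}
By Corollary \ref{Sigma survives} there are non-zero operations of positive degree, and the least such degree $d$ satisfies $d \leq p+1 < p^2$. Let $\varphi \neq 0$ be an operation of degree $d$. Its shifts have smaller degree, so they are constants. Setting $x = 1$ in Proposition \ref{Shifts}, we obtain
$$\varphi([u,v]) = \sum_{i,j} h_1^i h_2^j \, \partial_{i,j}(\varphi)$$
in $\Chb(P_D \times P_D)$, where $u$ and $v$ are the projections. The left hand side is zero by Corollary \ref{Low degree}, and the monomials on the right hand side are linearly independent by Proposition \ref{Operations on generators}. Thus all shifts of $\varphi$ vanish. As $\varphi$ is not constant, Proposition \ref{Kernel of shifts} shows that $g_D$ cannot be trivial.
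\end{proof}
\begin{thm}\label{Main theorem}
Let $A$ be a central simple algebra over a field $F$. A prime $p$ divides the order of the generic element $g_A \in \SK_1(A_{F(G_A)})$ if and only if $p^2$ divides $\ind(A)$.
\end{thm}
\begin{proof}
The order is finite and the condition is necessary by Lemma \ref{Standard facts} (ii). Suppose that $p^2$ divides $\ind(A)$. By Lemma \ref{Standard facts} (iv) there is an extension $F \subset K$ such that $A_K$ is Brauer equivalent to a division algebra $D$ of degree $p^2$. Put $L = K(G_D)$. The group $\SK_1(A_L) \cong \SK_1(D_L)$ is killed by $p^2$, and it is non-trivial by Theorem \ref{Vanishing shifts}. By Lemma \ref{Generic order} it is also killed by the order of $g_A$, which must therefore be divisible by $p$.
\end{proof}
For $p = 2$ this recovers Merkurjev's theorem \cite{Mer93,Mer06}.

Recall that an integral variety is retract rational if the identity of some non-empty open subset factors through an open subset of an affine space, see \cite[\S 1]{CTS}. This property is preserved by field extensions and by stable birational equivalence \cite{Saltman}. In particular, stably rational varieties are retract rational.
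\begin{cor}\label{Retract rationality}
For a central simple $F$-algebra $A$, the following are equivalent:
\begin{enumerate}
\item[(i)] The index of $A$ is squarefree.
\item[(ii)] The group $\SK_1(A_K)$ is trivial for all field extensions $F \subset K$.
\item[(iii)] The variety $\SL_1(A)$ is retract rational.
\end{enumerate}
\end{cor}
\begin{proof}
Wang's theorem and Theorem \ref{Main theorem} show that (i) and (ii) are equivalent. The equivalence of (ii) and (iii) is known, compare \cite{Gille}, and we recall the argument. If (ii) holds, then for some $m$ the product of commutators $w \colon \GL_1(A)^{2m} \rightarrow G_A$ has a section over a non-empty open subset $U$. The identity of $U$ then factors through $w^{-1}(U)$, which is open in an affine space. Conversely, assume that the identity of a non-empty open $U \subset G_A$ factors through an open subset of an affine space. Then any two points of $U(K)$ are $R$-equivalent. For infinite $K$, Lemma \ref{Standard facts} (iii) and \eqref{Density} give $\SK_1(A_K) = 0$, and for finite $K$ the algebra $A_K$ is split.
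\end{proof}
This also applies to other groups of type A.
\begin{cor}
The following groups are not retract rational:
\begin{enumerate}
\item[(i)] The special unitary group $\SU(A,\tau)$, where $A$ is an algebra over a separable quadratic field extension of $F$ whose index is not squarefree, and $\tau$ is an $F$-linear unitary involution on $A$.
\item[(ii)] The quotient $\SL_1(A)/\mu_d$, where $A$ is an $F$-algebra of degree $de$ and $p^2$ divides both $e$ and $\ind(A)$.
\end{enumerate}
\end{cor}
\begin{proof}
The group in (i) becomes $\SL_1(A)$ over the center of $A$. For (ii) we may extend $F$ and assume that $A = M_m(D)$ for a division algebra $D$ of degree $p^2$. Let $H \subset \GL_1(A) \times \mathbb{G}_{\mathrm{m}}$ be the subgroup given by $\Nrd(a) = t^e$. Its quotient by the torus of all pairs $(z,z^d)$ with $z$ a scalar is $\SL_1(A)/\mu_d$, so these two groups are stably birational. The projection $H \rightarrow \mathbb{G}_{\mathrm{m}}$ has kernel $\SL_1(A)$ and the section $t \mapsto (\diag(t^{e/p^2},1,\dotsc,1),t)$. Hence $H$ is also stably birational to $\SL_1(A)$, and Corollary \ref{Retract rationality} applies.
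\end{proof}
Since our criterion holds over every extension of $F$, it distinguishes norm one groups not only from rational varieties but also from each other. For this we use the index reduction formula for generalized Severi-Brauer varieties \cite{MPW}, which in the case at hand reads
\begin{equation}\label{Index reduction}
\ind(B_{F(\SB_p(A))}) = \gcd_{i \geq 1} \Bigl( \frac{p}{\gcd(i,p)} \ind(B \otimes A^{\otimes i}) \Bigr).
\end{equation}
\begin{cor}\label{Amitsur}
Let $A$ and $B$ be $F$-algebras whose indices are powers of $p$, with $\ind(A) \geq p^2$. If $\SL_1(A)$ and $\SL_1(B)$ are stably birational, then $A$ and $B$ generate the same subgroup of the Brauer group of $F$.
\end{cor}
\begin{proof}
By Corollary \ref{Retract rationality}, for every extension $F \subset K$ we have $\ind(A_K) \leq p$ if and only if $\ind(B_K) \leq p$. In particular $\ind(B) \geq p^2$, and the left hand side of \eqref{Index reduction} is at most $p$. Let $\alpha$ and $\beta$ be the Brauer classes of $A$ and $B$, and assume that they generate different subgroups. Then $\beta + i\alpha \neq 0$ for all $i$ prime to $p$, so \eqref{Index reduction} yields an integer $j$ with $\ind(\beta + pj\alpha) \leq p$. By symmetry we also have $\ind(\alpha + pj'\beta) \leq p$ for some $j'$. Both classes are killed by $p$, which gives $p\alpha = p^3jj'\alpha$ and hence $p\alpha = 0$. But then $\ind(\beta) = \ind(\beta + pj\alpha) \leq p$, a contradiction.
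\end{proof}
\begin{rem}
Theorem \ref{Main theorem} determines the primes dividing the order of $g_A$, but not the order itself. If $\ind(A) = p^k$ with $k \geq 1$, then Wang's theorem and a transfer argument show that the order divides $p^{k-1}$. It is therefore exactly $p$ for $k = 2$. We do not know whether it equals $p^{k-1}$ for every algebra when $k \geq 3$.
\end{rem}

\end{document}
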